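\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introque}[introthm]{Question}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\quo}[1]{\overline{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
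\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title[An Effective Local--Global Principle]{An Effective Form of Pfister's Local--Global Principle for Systems of Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of First, some multiple of a system of quadratic forms is hyperbolic precisely when the involution-trace form of its algebra of adjoints is torsion. We determine, up to an absolute constant, how large the required multiple can be. If the trace form has rank $r$ and order $m$, then the order of the system lies between $m$ and $m(r+9)^2$, over any field of characteristic not $2$. Pairs of forms show that the upper bound cannot be lowered below $mr(r-4)/32$ when $4\mid r$. The same bounds hold for finite-dimensional algebras with involution. In the central simple case, this replaces an exponential bound of Becher and Unger with a polynomial one.
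\end{abstract}

\maketitle

\section*{Introduction}

Fix a field $K$ with $\Char K\neq 2$, and let $\calQ=\{q_i\}_{i\in I}$ be a system of quadratic forms on a finite-dimensional $K$-vector space $V$. The system is \emph{hyperbolic} if there are two complementary subspaces of $V$ on which all the $q_i$ vanish. Denote by $n\times\calQ$ the orthogonal sum of $n$ copies of $\calQ$. The \emph{order} $\ord\calQ$ is the least $n\in\N$ for which $n\times\calQ$ is hyperbolic, or $\infty$ if there is none. For a single form, Pfister's local-global principle says that the order is finite exactly when the signature vanishes at every ordering of $K$.

First \cite{First} extended this principle to systems. Let $A$ be the \emph{algebra of adjoints} of $\calQ$, namely
\[
A=\{(\phi,\psi^\op)\in\End(V)\times\End(V)^\op : q_i(\psi x,y)=q_i(x,\phi y)\text{ for all }i,x,y\}.
\]
It carries the involution $\sigma:(\phi,\psi^\op)\mapsto(\psi,\phi^\op)$ and the \emph{involution-trace form} $q_{A,\sigma}(x)=\Tr_{A/K}(x^\sigma x)$. According to \cite[Theorem~A]{First}, $\ord\calQ$ is finite if and only if $\sgn q_{A,\sigma}=0$, and it is then a power of $2$. In other words,
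\[
\ord\calQ<\infty\quad\iff\quad\ord q_{A,\sigma}<\infty .
\]
The proof goes through Zorn's lemma and yields no bound for the first order in terms of the second. Our main result supplies one.

\begin{introthm}\label{TH:A}
Let $r$ be the rank of $q_{A,\sigma}$. Then
\[
\ord q_{A,\sigma}\ \le\ \ord\calQ\ \le\ (r+9)^2\cdot\ord q_{A,\sigma}.
\]
\end{introthm}

There is no further assumption on the field, on the number of forms, or on their nondegeneracy. The theorem also has content when $K$ is not real, in which case the signature criterion is vacuous.

One might expect a factor which is linear in $r$. Our second result shows that the square is necessary, already for pairs of forms and for every order of the trace form. Thus, the upper bound in Theorem~\ref{TH:A} is optimal up to an absolute constant.

\begin{introthm}\label{TH:B}
Let $m$ be a power of $2$ and let $r\geq 8$ be a multiple of $4$. There exist a real field $K$ and a pair $\calQ=\{q_1,q_2\}$ on $K^r$, with $q_1$ unimodular, such that $q_{A,\sigma}$ has rank $r$, the form $m\times q_{A,\sigma}$ is hyperbolic, and
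\[
\ord\calQ\ \ge\ \tfrac{1}{32}\,m\,r(r-4).
\]
\end{introthm}

We deduce Theorem~\ref{TH:A} from a statement about arbitrary finite-dimensional algebras with involution (Theorem~\ref{TH:algebras}). The qualitative version of that statement is due to Lewis and Unger \cite{LU} for central simple algebras and to First \cite[Theorem~3.3]{First} in general.

The closest earlier quantitative work known to us is that of Becher and Unger \cite[\S7]{BU}. They raised the problem of bounding the order of a central simple algebra with involution by means of its degree and the order of its tensor square. They treated quaternion algebras, and in arbitrary degree they obtained a bound exponential in the degree when the tensor square is hyperbolic \cite[Theorems~7.1, 7.2]{BU}. We obtain a polynomial bound.

\begin{introcor}\label{CR:C}
Let $(A,\sigma)$ be a central simple $K$-algebra of degree $v$ with an involution of the first kind. Then
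\[
\ord(A,\sigma)\le (v^2+9)^2\cdot\ord\big((A,\sigma)\otimes_K(A,\sigma)\big).
\]
In particular, $\ord q\le(v^2+9)^2\ord(q\otimes q)$ for every unimodular quadratic form $q$ of dimension $v$.
\end{introcor}

Our optimality claim concerns the rank $r$. In terms of $\dim V$ we have not found the best exponent. Since $r\le 2(\dim V)^2$, it is at most $4$. It is at least $2$, even for a single form (Example~\ref{EX:single}). This leaves:

\begin{introque}
Is there an absolute constant $c$ such that every system $\calQ$ on $V\neq 0$ satisfies $\ord\calQ\le c\,(\dim V)^2\ord q_{A,\sigma}$?
\end{introque}

The paper \cite{First} also contains a second local-global principle, for nonsingular pairs, which Xu \cite{Xu} has shown to fail for singular pairs. It plays no role here.

\medskip

Section~\ref{sec:prelim} collects the results we cite. Section~\ref{sec:examples} contains the examples and proves Theorem~\ref{TH:B}. In Section~\ref{sec:squares} we bound the torsion in the Witt group of a field linearly in its transcendence degree over $\Q$. Section~\ref{sec:algebras} reduces the problem for algebras with involution to a quadratic form over a field of transcendence degree about $mr^2/8$, where $m=\ord q_{A,\sigma}$. Theorem~\ref{TH:A} and Corollary~\ref{CR:C} are derived in Section~\ref{sec:proof}.

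\section{Preliminaries}\label{sec:prelim}

Fields have characteristic different from $2$. Algebras with involution are finite-dimensional, and involutions fix the base field. Quadratic forms may be degenerate; the nondegenerate ones are called unimodular. A form is hyperbolic if and only if its unimodular part is hyperbolic in the usual sense \cite[Proposition~1.1]{First}. Its order is therefore the order of this part in the Witt group $W(K)$.

We shall use the following classical facts, for which we refer to \cite[Chapters~VII--XI]{Lam}.

\begin{thm}\label{TH:classical}
Let $K$ be a field.
\begin{enumerate}[label=(\roman*)]
\item (Pfister) An isotropic Pfister form is hyperbolic. The nonzero values of a Pfister form are its similarity factors. This applies to $m\times\langle1\rangle$ when $m$ is a power of $2$.
\item (Scharlau's norm principle) If a unimodular form $q$ becomes hyperbolic over a finite field extension $L/K$, then every element of $N_{L/K}(L^\times)$ is a similarity factor of $q$.
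\item (Cassels, Pfister) If $f\in K[t_1,\dots,t_N]$ is a sum of $\ell$ squares in $K(t_1,\dots,t_N)$, then every value of $f$ on $K^N$ is a sum of $\ell$ squares in $K$.
\item (Cassels) The element $x_1^2+\dots+x_\ell^2$ is not a sum of fewer than $\ell$ squares in $\R(x_1,\dots,x_\ell)$.
\item (Pfister) A class in $W(K)$ is torsion if and only if all its signatures vanish, and its order is then a power of $2$. If $K$ is real, the torsion ideal is generated by the forms $\langle1,-w\rangle$ with $w$ a nonzero sum of squares.
\end{enumerate}
\end{thm}

Let $(A,\sigma)$ be a $K$-algebra with involution. It is \emph{hyperbolic} if $e+e^\sigma=1$ for some idempotent $e$. We write $n\times(A,\sigma)$ for its tensor product with $\mathrm{M}_n(K)$ endowed with the transpose. The order $\ord(A,\sigma)$ and the form $q_{A,\sigma}$ are defined as in the introduction. We call $(A,\sigma)$ \emph{simple} if $A\neq 0$ and its only $\sigma$-stable ideals are $0$ and $A$. It is \emph{central simple} if, moreover, the central elements fixed by $\sigma$ are the scalars.

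\begin{prp}[First]\label{PR:First}
Let $(A,\sigma)$ be a $K$-algebra with involution and let $n\in\N$.
\begin{enumerate}[label=(\roman*)]
\item If $(A,\sigma)$ is the algebra of adjoints of $\calQ$, then $n\times\calQ$ is hyperbolic if and only if $n\times(A,\sigma)$ is.
\item $n\times(A,\sigma)$ is hyperbolic if and only if $A^n$ is the direct sum of two right submodules on which the hermitian form $\sum_i x_i^\sigma y_i$ vanishes. The integers $n$ with this property, if any, are the multiples of $\ord(A,\sigma)$.
\end{enumerate}
Suppose now that $\Char K=0$, and write $A/\Jac A$, with the induced involution, as a product $\prod_{i=1}^t(A_i,\sigma_i)$ of simple algebras with involution.
\begin{enumerate}[label=(\roman*),start=3]
\item $n\times(A,\sigma)$ is hyperbolic if and only if every $n\times(A_i,\sigma_i)$ is.
\item There are $\alpha_i\in\Q_{>0}$ with $q_{A,\sigma}\cong\bigoplus_i\alpha_i\,q_{A_i,\sigma_i}\oplus\langle0,\dots,0\rangle$.
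\item $\sgn_P q_{A,\sigma}\ge0$ for every ordering $P$ of $K$.
\end{enumerate}
\end{prp}

Part (i) is in \cite[\S4]{First}, part (ii) is \cite[Proposition~3.1, Corollary~3.2]{First}, and (iii)--(v) follow from \cite[Lemmas~3.4--3.6]{First}. In characteristic $0$ the forms $q_{A_i,\sigma_i}$ are unimodular, so the rank of $q_{A,\sigma}$ is $\sum_i\dim A_i$.

Let $q$ be a unimodular form on a space $W$. Let $C$ be $K$, a quadratic field extension of $K$, or a quaternion division $K$-algebra. Give $C$ its standard involution $x\mapsto\quo{x}$ and its norm form $N_C(x)=\quo{x}x$. We write $\Ad(q,C)$ for $\End(W)\otimes_KC$, where $\End(W)$ carries the involution adjoint to $q$. Diagonalizing $q$ shows that
\begin{equation}\label{EQ:Ad}
q_{\Ad(q,C)}\cong\langle\dim q\cdot\dim C\rangle\otimes q\otimes q\otimes N_C .
\end{equation}
By Jacobson's theorem \cite[Chapter~10, \S1]{Scharlau},
\begin{equation}\label{EQ:Jacobson}
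n\times\Ad(q,C)\text{ is hyperbolic}\iff n\times(q\otimes N_C)\text{ is hyperbolic}.
\end{equation}
The algebras $\Ad(q,C)$ are the split algebras with orthogonal involution, the split algebras with unitary involution whose center is a field, and the algebras of index $2$ with symplectic involution. As in \cite[\S7]{BU}, we reduce to these by means of the following theorem.

\begin{thm}[Karpenko, Tignol]\label{TH:Karpenko}
Let $(B,\tau)$ be a central simple algebra with involution over a field $L$, and suppose that $n\times(B,\tau)$ is not hyperbolic. Then there is a field extension $F/L$ such that $n\times(B,\tau)_F$ is not hyperbolic and $(B,\tau)_F\cong\Ad(q,C)$ for some $q$ and $C$ over $F$.
\end{thm}

This is the hyperbolicity theorem applied to $n\times(B,\tau)$. See \cite{Kar1} for orthogonal involutions, Tignol's appendix to \cite{Kar1} for symplectic ones, and \cite{Kar2} for unitary ones.

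\section{Examples}\label{sec:examples}

Given an \'etale $K$-algebra $E$ and $c\in E^\times$, let $T_E\langle c\rangle$ denote the unimodular form $x\mapsto\Tr_{E/K}(cx^2)$.

Theorem~\ref{TH:B} rests on the observation that an \'etale algebra of dimension $k$ can store a sum of about $mk^2/2$ squares. For $m=1$, one takes the algebra generated by a symmetric $k\times k$ matrix $S$ and considers $\Tr(S^2)$. For general $m$, we add one row and column at a time and replace the squares of the new entries with sums of $m$ squares. A similar bordering device is used to construct $\beta$-ensembles of random matrices; see \cite{FR}.

\begin{lem}\label{LM:border}
Let $K$ be real, let $m$ be a power of $2$, and let $u_1,\dots,u_{k-1}\in K^\times$ be such that $u_j$ is a sum of $mj$ squares. Then there are a $k$-dimensional \'etale $K$-algebra $E=K[\theta]$ and $c\in E^\times$ with
\[
m\times T_E\langle c\rangle\cong mk\times\langle1\rangle
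\qquad\text{and}\qquad
\Tr_{E/K}(\theta^2)=2(u_1+\dots+u_{k-1}).
\]
\end{lem}

\begin{proof}
For $k=1$ take $E=K$, $\theta=0$ and $c=1$. Suppose that $E,\theta,c$ have been found for $k$, and let $u=u_k$ be a nonzero sum of $mk$ squares.

The form $\rho=m\times T_E\langle c\rangle$ on $E^m$ is anisotropic, and $\rho(x)=u$ for some $x\in E^m$. We may assume that $x$ has a nonzero component $x'\in(E')^m$ for every field factor $E'$ of $E$. Indeed, the reflection along $v\neq0$ replaces $x'$ with
\[
\rho(v)^{-1}\big(\rho(v)x'-2\rho(x,v)v'\big).
\]
The expression in parentheses is a nonzero polynomial function of $v$. This is clear if $x'=0$, and otherwise follows by taking $v=x$. As $K$ is infinite, some $v$ works for all $E'$.

Write $x=(x_1,\dots,x_m)$ and $y=\sum_l x_l^2$. If $y$ vanished in some $E'$, then $x'$ would be an isotropic vector of $\rho$. Hence $y\in E^\times$. Put $z=cy$. Then $\Tr_{E/K}(z)=u$, and Theorem~\ref{TH:classical}(i), applied over each $E'$, gives $m\times T_E\langle z\rangle\cong\rho$. The form $b=T_E\langle z\rangle\oplus\langle1\rangle$ on $W=E\oplus K$ thus satisfies
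\[
m\times b\cong m(k+1)\times\langle1\rangle .
\]
In particular, $b$ is anisotropic. Define $S\in\End(W)$ by
\[
S(e,\alpha)=\big(\theta e+\alpha,\ \Tr_{E/K}(ze)\big).
\]
The value $b(S(e,\alpha),(e',\alpha'))=\Tr_{E/K}\big(z(\theta ee'+\alpha e'+\alpha'e)\big)$ is symmetric in its two arguments, so $S$ is self-adjoint. The block form of $S$ shows that
\[
\Tr(S^2)=\Tr_{E/K}(\theta^2)+2\Tr_{E/K}(z)=2(u_1+\dots+u_k).
\]

Let $\tilde E=K[S]$ and $w_0=(0,1)$. By induction on $j$, the space $\tilde Ew_0$ contains every $(\theta^j,0)$. Therefore $a\mapsto aw_0$ is an isomorphism of $\tilde E$-modules $\tilde E\to W$. A self-adjoint operator of square $0$ on an anisotropic space is $0$, so $\tilde E$ is reduced, hence \'etale. Write the functional $a\mapsto b(w_0,aw_0)$ as $a\mapsto\Tr_{\tilde E/K}(\tilde ca)$. Then $b(aw_0)=\Tr_{\tilde E/K}(\tilde ca^2)$, and $\tilde c$ is invertible because $b$ is unimodular. The triple $\tilde E,S,\tilde c$ has the required properties for $k+1$.
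\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:B}]
Write $r=4k$ and $\ell=m\binom k2=\frac1{32}mr(r-4)$. Let $K=\R(x_1,\dots,x_\ell)$ and $w=2(x_1^2+\dots+x_\ell^2)$. Divide the variables into groups of sizes $m,2m,\dots,(k-1)m$, and let $u_j$ be the sum of the squares of the $j$-th group. Lemma~\ref{LM:border} provides $E$ and $c$ such that $T_E\langle1\rangle$ represents $w$. Choose a diagonalization
\[
T_E\langle1\rangle\cong\langle w_1,\dots,w_k\rangle,\qquad w_1=w,
\]
and consider the $r$-dimensional \'etale algebra
\[
A=E[X]/(X^2+c)\times\prod_{i=1}^kK[X]/(X^2+w_i).
\]
Since $2$ is a square in $K$,
\[
T_A\langle1\rangle\cong T_E\langle1\rangle\oplus T_E\langle-c\rangle\oplus(k\times\langle1\rangle)\oplus\langle-w_1,\dots,-w_k\rangle .
\]
The first and last summands cancel in $W(K)$. The middle two cancel after multiplication by $m$. Hence $m\times T_A\langle1\rangle$ is hyperbolic.

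As $K$ is infinite, $A=K[\eta]$ for some $\eta$. Let $\calQ$ consist of the forms $q_1(x)=\Tr_{A/K}(x^2)$ and $q_2(x)=\Tr_{A/K}(\eta x^2)$ on $V=A$. A pair $(\phi,\psi^\op)$ lies in the algebra of adjoints if and only if $\psi$ is the $q_1$-adjoint of $\phi$ and $\phi$ commutes with multiplication by $\eta$. This means that $\phi=\psi$ is multiplication by an element of $A$. The algebra of adjoints is therefore $(A,\id)$, and its involution-trace form is $T_A\langle1\rangle$.

Suppose that $n\times\calQ$ is hyperbolic. By Proposition~\ref{PR:First}, $n\times\langle1\rangle$ is hyperbolic over the factor $K(\sqrt{-w})$ of $A$. Since $w$ is the norm of $\sqrt{-w}$, Theorem~\ref{TH:classical}(ii) shows that $w$ is a sum of $n$ squares in $K$. Thus $n\geq\ell$, by Theorem~\ref{TH:classical}(iv).
\end{proof}

The next example shows that growth which is quadratic in $\dim V$ occurs for single forms as well.

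\begin{example}\label{EX:single}
Let $m$ be a power of $2$ and let $k\ge1$. Pfister constructed fields of characteristic $0$ whose level is any given power of $2$ \cite[Chapter~XI]{Lam}. We may thus choose $K_0$ of characteristic $0$ such that $\langle1\rangle$ has order $4^km$ in $W(K_0)$. Put $K=K_0(\!(t_0)\!)\cdots(\!(t_k)\!)$. Write $\pi=\bigotimes_{i=0}^k\langle1,t_i\rangle=\langle1\rangle\oplus\pi'$ and
\[
q=\pi'\oplus\big((2^k-1)\times\langle-1\rangle\big).
\]
In $W(K)$ we have $q=\pi-2^k$ and $\pi^2=2^{k+1}\pi$, so $q^2=4^k$. By Springer's theorem, $W(K)$ is a free $W(K_0)$-module on the square-free monomials in the $t_i$. The coefficient of $t_0$ in $q$ is $1$. Consequently,
\[
\ord(q\otimes q)=m\qquad\text{and}\qquad\ord q=4^km>\tfrac19\,m(\dim q)^2 .
\]
The algebra of adjoints of $\{q\}$ is $\Ad(q,K)$, whose involution-trace form is similar to $q\otimes q$ by \eqref{EQ:Ad}.
\end{example}

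\section{Sums of Squares and Transcendence Degree}\label{sec:squares}

This section provides the following tool.

\begin{prp}\label{PR:trdeg}
Let $k$ be a field of transcendence degree at most $d$ over $\Q$. Then the torsion subgroup of $W(k)$ is annihilated by a power of $2$ not exceeding $8d+8$.
\end{prp}

The classical bounds of this kind are exponential in $d$ (see the introduction of \cite{Benoist}), which is not enough for our purpose. We give a complete proof of the linear bound and make no attempt to optimize its constants.

Let $B_N\subseteq\Q(t_1,\dots,t_N)$ be the ring of fractions $g/\prod_j(1+t_j^2)^e$ in which $e\geq0$ and $g\in\Q[t_1,\dots,t_N]$ has degree at most $2e$ in each variable. Its elements are continuous real functions on the torus $\T^N=\PP^1(\R)^N$. The elements
\[
u_j=\frac1{1+t_j^2},\qquad v_j=\frac{t_j}{1+t_j^2}
\]
separate points, so $B_N$ is dense in $C(\T^N,\R)$ by the Stone--Weierstrass theorem.

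\begin{lem}\label{LM:torus}
If $f\in B_N$ is strictly positive on $\T^N$, then $f$ is a sum of $2N+4$ squares in $\Q(t_1,\dots,t_N)$.
\end{lem}

\begin{proof}
We use induction on $N$, the case $N=0$ being the four-square theorem. Let $N\ge1$ and write $t=t_N$, $B=B_{N-1}$ and $E=\Q(t_1,\dots,t_{N-1})$. We have $f=g/(1+t^2)^e$ with $e>0$ even and
\[
g=g_0t^{2e}+g_1t^{2e-1}+\dots+g_{2e}\in B[t].
\]
It is enough to treat $g$. Note that $g_0=f|_{t=\infty}$ is strictly positive on $\T^{N-1}$.

Let $z_1,\dots,z_{2e}$ be the roots of $g$ in an algebraic closure $\quo E$, listed with multiplicity, and fix $i=\sqrt{-1}$. For $\rho=\pm\sqrt{g_0}$ and $S\subseteq\{1,\dots,2e\}$ with $|S|=e$, put
\[
y_{\rho,S}=\rho+\frac1{2i}\Big(\sum_{j\notin S}z_j-\sum_{j\in S}z_j\Big),
\qquad
\chi(Y)=\prod_{\rho,S}(Y-y_{\rho,S}).
\]
The expression for $\chi$ is symmetric in the $z_j$ and invariant under changing the sign of $\sqrt{g_0}$ or of $i$. Its coefficients are therefore universal polynomials over $\Q$ in $g_0$ and the $g_j/g_0$. In particular $\chi\in B[g_0^{-1}][Y]$, and forming $\chi$ commutes with evaluation at points of $\T^{N-1}$.

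\smallskip
\emph{Step 1. Every nonzero value $\chi(c)$ with $c\in E$ is represented by the Pfister form $\langle1,1,-g,-g\rangle$ over $E(t)$.}

Given $\rho$ and $S$, define $\alpha,\beta\in\quo E[t]$ by
\[
\alpha+i\beta=\rho\prod_{j\in S}(t-z_j),\qquad\alpha-i\beta=\rho\prod_{j\notin S}(t-z_j).
\]
Then $g=\alpha^2+\beta^2$ and $y_{\rho,S}=\alpha_e+\beta_{e-1}/\alpha_e$, where a subscript $l$ denotes the coefficient of $t^l$. The Galois group of $\quo E/E$ preserves the multiset of the pairs $(\alpha,\beta)$. Grouping the factors of $\chi(c)$ into orbits, we see that $\chi(c)$ is a product of norms $N_{L/E}(c-y_{\rho,S})$, where $L$ is generated over $E$ by the coefficients of the corresponding $\alpha$ and $\beta$. The form $\langle1,1,-g,-g\rangle$ is isotropic over each $L(t)$. Theorem~\ref{TH:classical}(i) and~(ii) now give the claim.

\smallskip
\emph{Step 2. There is $c\in B$ such that $\chi(c)$ is strictly negative on $\T^{N-1}$.}

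At a point of $\T^{N-1}$, the polynomial $g$ becomes a real polynomial of degree $2e$ without real roots. Exactly $e$ of its roots lie in the lower half-plane. Since
\[
\Real y_{\rho,S}=\rho+\frac12\Big(\sum_{j\notin S}\Imag z_j-\sum_{j\in S}\Imag z_j\Big),
\]
this real part is maximal for exactly one pair $(\rho,S)$. Let $y_1>y_2$ be the two largest real parts of the roots of $\chi$, counted with multiplicity. As $\chi$ has real coefficients, $y_1$ is a simple real root. Since $\chi$ is monic, it is negative on the interval $(y_2,y_1)$. The functions $y_1,y_2$ are continuous on the compact space $\T^{N-1}$. By density there is $c\in B$ with $y_2<c<y_1$ everywhere, as required.

\smallskip
For this $c$ and large $l$, the element $w=-g_0^{2l}\chi(c)$ lies in $B$ and is strictly positive on $\T^{N-1}$. By induction it is a sum of $2N+2$ squares in $E$. Step~1 gives $a_1,a_2,b_1,b_2\in E(t)$ with
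\[
g\cdot(b_1^2+b_2^2)=w+a_1^2+a_2^2 .
\]
The right-hand side is nonzero and is a sum of $N+2$ sums of two squares. Dividing each of these by $b_1^2+b_2^2$ yields again a sum of two squares. Hence $g$ is a sum of $2N+4$ squares.
\end{proof}

\begin{lem}\label{LM:level}
Let $F$ be a nonreal field of transcendence degree at most $d$ over $\Q$. Then $-1$ is a sum of $4d+6$ squares in $F$.
\end{lem}

\begin{proof}
Choose $z=(z_0,\dots,z_l)\in F^{l+1}$ with $z_0=1$ and $\sum_\nu z_\nu^2=0$. Let $Z\subseteq\PP^l(\C)$ be the common zero set of the homogeneous polynomials over $\Q$ which vanish at $z$. It is compact and semialgebraic, has real dimension at most $2d$, and does not meet $\PP^l(\R)$.

Put $N=2d+1$, and let $\Lambda$ be the space of tuples $(a_j,b_j)_{j=1}^N$ of real linear forms in $l+1$ variables. For $\zeta\in Z$, the real bilinear form $(a,b)\mapsto\Imag\big(a(\zeta)\quo{b(\zeta)}\big)$ is nonzero, because $\zeta$ is not a real point. The conditions
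\begin{equation}\label{EQ:bad}
\Imag\big(a_j(\zeta)\quo{b_j(\zeta)}\big)=0\qquad(j=1,\dots,N)
\end{equation}
therefore define a closed semialgebraic subset of $Z\times\Lambda$ of dimension at most $2d+\dim\Lambda-N<\dim\Lambda$. Its image in $\Lambda$ is closed and nowhere dense. We may thus choose $a_j,b_j$ with rational coefficients such that no $\zeta\in Z$ satisfies \eqref{EQ:bad}. We may also require $b_j(z)(a_j(z)^2+b_j(z)^2)\neq0$ for all $j$, since these expressions are nonzero polynomials in the coefficients of $a_j,b_j$.

Let $\tau_j=a_j(z)/b_j(z)$, and let $\varphi:B_N\to F$ be evaluation at $(\tau_1,\dots,\tau_N)$. We claim that $\ker\varphi$ has no common zero on $\T^N$.

Suppose that $p$ is a common zero. Evaluation at $p$ then factors through a homomorphism $\varphi(B_N)\to\R$. This extends to a place $\xi:F\to\C\cup\{\infty\}$ by \cite[Theorem~5.21]{AM}. Choose $\nu$ with $z_\nu\neq 0$ such that $\xi$ is finite on all coordinates of $z/z_\nu$. Then $\zeta=\xi(z/z_\nu)$ defines a point of $Z$. By the choice of the linear forms, there is $j$ with
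\[
\xi(\tau_j)=a_j(\zeta)/b_j(\zeta)\in\C\setminus\R .
\]
On the other hand, apply $\xi$ to the identities $\varphi(u_j)(1+\tau_j^2)=1$ and $\varphi(v_j)=\tau_j\varphi(u_j)$. We get $u_j(p)\ne0$ and $\xi(\tau_j)=v_j(p)/u_j(p)\in\R$. This contradiction proves the claim.

By compactness, some sum of squares $f_0$ of elements of $\ker\varphi$ is greater than $1$ on $\T^N$. By Lemma~\ref{LM:torus}, $f=f_0-1$ is a sum of $2N+4=4d+6$ squares in $F(t_1,\dots,t_N)$. Multiply $f$ by an even power of $\prod_j(1+t_j^2)$ to obtain a polynomial, and apply Theorem~\ref{TH:classical}(iii). It follows that $\varphi(f)=-1$ is a sum of $4d+6$ squares in $F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PR:trdeg}]
Let $s$ be the largest power of $2$ with $s\le4d+6$, and put $h=2s$. Since $4\mid s$, we have $4d+6<h\le8d+8$. By Lemma~\ref{LM:level}, the Pfister form $h\times\langle1\rangle$ is hyperbolic over every nonreal algebraic extension of $k$. This settles the case where $k$ is nonreal.

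If $k$ is real and $w\in k^\times$ is a sum of squares, then $w$ is a norm from the nonreal field $k(\sqrt{-w})$. Hence $h\times\langle1,-w\rangle$ is hyperbolic by Theorem~\ref{TH:classical}(ii), and Theorem~\ref{TH:classical}(v) completes the proof.
\end{proof}

\section{The Order of an Algebra with Involution}\label{sec:algebras}

We now prove the effective counterpart of \cite[Theorem~3.3]{First}.

\begin{thm}\label{TH:algebras}
Let $(A,\sigma)$ be a $K$-algebra with involution and let $r$ be the rank of $q_{A,\sigma}$. If $m\times q_{A,\sigma}$ is hyperbolic, then $\ord(A,\sigma)$ is a power of $2$ not exceeding $m(r+9)^2$.
\end{thm}

The following two lemmas count the parameters needed to define the algebra and to witness the hyperbolicity of $m\times q_{A,\sigma}$. Both use standard arguments, from the theories of essential dimension and of multiples of Pfister forms, respectively.

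\begin{lem}\label{LM:descend-algebra}
Suppose that $\Char K=0$, and let $(B,\tau)$ be a semisimple $K$-algebra with involution. Then $(B,\tau)$ is defined over a subfield of $K$ of transcendence degree at most $2\dim B$ over $\Q$.
\end{lem}

\begin{proof}
Over an algebraic closure $\quo K$, a simple algebra with involution is a matrix algebra with the transpose, a matrix algebra with the standard symplectic involution, or a product of two matrix algebras with the exchange involution. We may therefore identify $(B,\tau)_{\quo K}$ with $(B_0,\tau_0)_{\quo K}$ for some $\Q$-algebra with involution $(B_0,\tau_0)$.

The algebra $B_{\quo K}$ is generated by two elements, for instance a tuple of diagonal matrices whose diagonal entries are all distinct, and the tuple of matrices with all entries equal to $1$. Generating pairs form a Zariski open set and $K$ is infinite, so $B$ is generated by two elements $x,y$. Let $k'\subseteq\quo K$ be the field generated by their $2\dim B$ coordinates in a basis of $B_0$.

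Choose a $K$-basis of $B$ consisting of monomials in $x,y$. It lies in $B_0\otimes_\Q k'$, and so is also a $k'$-basis of that algebra. Relative to this basis, the structure constants of $B$ and the matrix entries of $\tau$ lie in $K\cap k'$.
\end{proof}

\begin{lem}\label{LM:descend-hyperbolicity}
Let $k_0$ be a subfield of $K$, let $\psi$ be a unimodular form of dimension $r$ over $k_0$, and let $m$ be a power of $2$. If $m\times\psi$ is hyperbolic over $K$, then it is hyperbolic over a field obtained by adjoining to $k_0$ at most $m(r+1)^2/8$ elements of $K$.
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $r\geq1$, and write $\psi=\langle a_1,\dots,a_r\rangle$ and $\pi=m\times\langle1\rangle$. Over $K$, the form $\pi\otimes\psi$ has a totally isotropic subspace of dimension $mr/2$. This subspace meets the span of the first $mr/2+1$ basis vectors nontrivially. Scale a nonzero vector in the intersection so that one coordinate is $1$. We see that $\pi\otimes\psi$ is isotropic over a field $k_1\subseteq K$ generated over $k_0$ by at most $mr/2$ elements.

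If $\pi$ is isotropic over $k_1$, then it is hyperbolic there, and we are done because $mr/2\le m(r+1)^2/8$. Otherwise, there is a relation $\sum_ia_ib_i=0$ in which the $b_i$ are values of $\pi$ over $k_1$, not all zero. Put $b_i'=b_i$ if $b_i\neq0$, and $b_i'=1$ if $b_i=0$. Theorem~\ref{TH:classical}(i) gives
\[
\pi\otimes\psi_{k_1}\cong\pi\otimes\langle a_1b_1',\dots,a_rb_r'\rangle ,
\]
and the last diagonal form is isotropic. Hence $r\geq 2$, and $\pi\otimes\psi_{k_1}$ is Witt equivalent to $\pi\otimes\psi'$ for some unimodular form $\psi'$ of dimension $r-2$ over $k_1$. Now apply the induction hypothesis to $\psi'$ and note that
\[
\tfrac12mr+\tfrac18m(r-1)^2=\tfrac18m(r+1)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:algebras}]
Replacing $m$ with $\ord q_{A,\sigma}$, we may assume that $m$ is a power of $2$. Let $n$ be the largest power of $2$ with $n\le m(r+9)^2$. By Proposition~\ref{PR:First}(ii), it suffices to show that $n\times(A,\sigma)$ is hyperbolic.

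If $\Char K>0$, this holds because $4\mid n$ and $4\times\langle1\rangle$ is hyperbolic over the prime field. Assume therefore that $\Char K=0$, and suppose that $n\times(A,\sigma)$ is not hyperbolic. We use the notation $(A_i,\sigma_i)$ and $\alpha_i$ of Proposition~\ref{PR:First}.

\smallskip
\emph{Step 1. Enlarging the field.} By Proposition~\ref{PR:First}(iii), we may assume that $n\times(A_1,\sigma_1)$ is not hyperbolic. Let $L$ be the field of central elements of $A_1$ fixed by $\sigma_1$, and let $F/L$ be given by Theorem~\ref{TH:Karpenko}. Since $L/K$ is separable, $A_1\otimes_LF$ is a simple factor of $(A/\Jac A)_F=A_F/\Jac A_F$. Extending scalars to $F$ preserves the rank of $q_{A,\sigma}$ and the hyperbolicity of $m\times q_{A,\sigma}$. We may thus replace $K$ with $F$ and assume that $(A_1,\sigma_1)=\Ad(q,C)$. By \eqref{EQ:Jacobson},
\begin{equation}\label{EQ:not-hyp}
n\times(q\otimes N_C)\text{ is not hyperbolic over }K.
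\end{equation}

\emph{Step 2. Shrinking the field.} A diagonalization of $q$ and a presentation of $C$ involve $\dim q+\log_2\dim C\le2\dim A_1$ elements of $K$. Apply Lemma~\ref{LM:descend-algebra} to the remaining factors and recall that $\sum_i\dim A_i=r$. We obtain a subfield $k_0\subseteq K$, of transcendence degree at most $2r$ over $\Q$, over which $q$, $C$ and all the $(A_i,\sigma_i)$ have models $q^0$, $C^0$ and $(A_i^0,\sigma_i^0)$. Here we take $(A_1^0,\sigma_1^0)=\Ad(q^0,C^0)$. The form
\[
\psi=\bigoplus_i\alpha_i\,q_{A_i^0,\sigma_i^0}
\]
over $k_0$ is unimodular of dimension $r$, and $m\times\psi_K$ is hyperbolic by Proposition~\ref{PR:First}(iv). By Lemma~\ref{LM:descend-hyperbolicity}, $m\times\psi$ is hyperbolic over a field $k$ with $k_0\subseteq k\subseteq K$ whose transcendence degree $d$ over $\Q$ satisfies
\[
d\le2r+\tfrac18m(r+1)^2 .
\]

\emph{Step 3. Signatures over $k$.} Let $P$ be an ordering of $k$, which need not extend to $K$. Then $\sgn_P\psi_k=0$. The $\alpha_i$ are positive rational numbers, so by Proposition~\ref{PR:First}(v), each summand of $\psi_k$ has nonnegative signature. All these signatures must vanish. For the first summand, \eqref{EQ:Ad} gives
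\[
(\sgn_Pq^0_k)^2\cdot\sgn_P(N_{C^0})_k=0 ,
\]
and hence $\sgn_P(q^0\otimes N_{C^0})_k=0$.

Thus $(q^0\otimes N_{C^0})_k$ is torsion in $W(k)$. By Proposition~\ref{PR:trdeg}, it is annihilated by a power of $2$ not exceeding
\[
8d+8\le m(r+1)^2+16r+8\le m(r+9)^2 .
\]
This power of $2$ divides $n$. So $n\times(q^0\otimes N_{C^0})$ is hyperbolic over $k$, and hence over $K$, contrary to \eqref{EQ:not-hyp}.
\end{proof}

\section{Proofs of Theorem~\ref{TH:A} and Corollary~\ref{CR:C}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{TH:A}]
By Proposition~\ref{PR:First}(i), $\ord\calQ=\ord(A,\sigma)$. The upper bound is therefore Theorem~\ref{TH:algebras}.

For the lower bound, suppose that $n\times\calQ$ is hyperbolic. By Proposition~\ref{PR:First}(ii), $A^n$ is the direct sum of two submodules on which $\sum_ix_i^\sigma x_i$ vanishes. Applying $\Tr_{A/K}$ shows that $n\times q_{A,\sigma}$ vanishes on both, so it is hyperbolic.
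\end{proof}

\begin{proof}[Proof of Corollary~\ref{CR:C}]
If $\Char K>0$, then $\ord(A,\sigma)\le4$ and there is nothing to prove. Let $\Char K=0$. By \cite[\S11.A]{KMRT}, the algebra $(A,\sigma)\otimes_K(A,\sigma)$ is split and its involution is adjoint to the form $x\mapsto\Trd(x^\sigma x)$. This form equals $v^{-1}q_{A,\sigma}$ and has rank $v^2$. The order of the tensor square is therefore $\ord q_{A,\sigma}$, and Theorem~\ref{TH:algebras} applies. The last assertion is the case $(A,\sigma)=\Ad(q,K)$.
\end{proof}

\end{document}
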